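\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\Rea}{Re}

\title[A Burns--Krantz theorem on bounded domains]{An elementary proof of a Burns--Krantz theorem for bounded domains}
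\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lou, Qiao, Wang and Zhong recently showed that a holomorphic self-map $f$ of a bounded convex domain is the identity if $f(z)=z+o(|z-p|^3)$ in one non-tangential region at a $C^{1,\alpha}$ boundary point $p$. They also found the sharp order of contact at a nonsmooth point in terms of the tangent cone. We give a short proof of both theorems from the Schwarz lemma, the maximum principle and Cauchy's estimate in one variable. The proof makes no use of convexity, so both theorems extend to nonconvex bounded domains.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain, and let $f$ belong to the set $\Hol(\Omega,\Omega)$ of its holomorphic self-maps. Cartan showed that first order contact of $f$ with the identity at one point of $\Omega$ forces $f=\id_\Omega$. At a boundary point $p$ more contact is needed. For smooth strongly pseudoconvex domains, Burns and Krantz~\cite{BK} found the sufficient condition
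\[
f(z)=z+o(|z-p|^3)\qquad(z\to p),
\]
which cannot be improved even in the unit disc.

Huang~\cite{Huang} localized their theorem to a single strongly pseudoconvex point. He also treated convex domains of finite type, with an exponent that grows with the type. Zimmer~\cite{Zimmer} obtained the exponent $4$ for all bounded convex domains with $C^2$ boundary. Recently Lou, Qiao, Wang and Zhong~\cite[Theorem~1.1]{LQWZ} reached the exponent $3$ by proving the following theorem for convex $\Omega$. The purpose of this paper is to give a simpler proof, in which convexity turns out to play no role.

\begin{theorem}\label{thm:smooth}
Let $\Omega\subset\C^n$, $n\geq1$, be a bounded domain whose boundary is $C^{1,\alpha}$ near $p\in\partial\Omega$, where $0<\alpha\leq1$. Fix $a>1$ and put
\[
\Gamma_a(p)=\{z\in\Omega:|z-p|<a\dist(z,\partial\Omega)\}.
\]
Then $\id_\Omega$ is the only map $f\in\Hol(\Omega,\Omega)$ with
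\[
f(z)=z+o(|z-p|^3)\qquad(\Gamma_a(p)\ni z\to p).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item As in~\cite{LQWZ}, Dini smoothness near $p$ is enough; see Remark~\ref{rem:dini}. By~\cite[Example~6.2]{LQWZ}, $C^1$ smoothness is not.
\item A conjecture attributed to Burns and Krantz predicts that some finite order of contact implies rigidity on a pseudoconvex domain of finite type; see~\cite[Conjecture~1.3]{Zimmer}. Theorem~\ref{thm:smooth} confirms it for bounded domains, with the exponent $3$.
\end{enumerate}
\end{remark}

Earlier non-tangential results, at strongly pseudoconvex points and on some fibered domains, are due to Baracco, Zaitsev and Zampieri~\cite{BZZ} and to Rong~\cite{Rong}. For recent work at nonsmooth points of complex ellipsoids, see Chavan~\cite{Chavan}.

The second theorem concerns boundary points that need not be smooth. Let $C_p$ be the open cone of all $v\in\C^n$ for which there is an $\eta>0$ such that
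\[
p+rv'\in\Omega\qquad(0<r<\eta,\ |v'-v|<\eta).
\]
If $C_p\neq\emptyset$, let $\theta_p$ be the supremum of those $\theta\in(0,\pi)$ for which $C_p$ contains an arc $\{e^{it}v:|t|\leq\theta/2\}$ with $|v|=1$. When $\Omega$ is convex, it contains the segment $(p,z]$ for each $z\in\Omega$. In that case $C_p=\bigcup_{s>0}s(\Omega-p)\neq\emptyset$, and $\theta_p$ is the angle introduced in~\cite{LQWZ}.

\begin{theorem}\label{thm:cone}
Let $p$ be a boundary point of a bounded domain $\Omega\subset\C^n$ with $C_p\neq\emptyset$, and let $m>1+2\pi/\theta_p$. Then $\id_\Omega$ is the only map $f\in\Hol(\Omega,\Omega)$ with
\[
f(z)=z+O(|z-p|^m)\qquad(\Omega\ni z\to p).
\]
\end{theorem}

\begin{remark}
The convex case is~\cite[Theorem~1.3]{LQWZ}, which settled a conjecture of Zimmer~\cite[Conjecture~1.8]{Zimmer}. The range of $m$ is optimal by~\cite[Example~6.2]{LQWZ}.
\end{remark}

Both theorems come from one estimate, which propagates the smallness of $f-\id_\Omega$ along an arbitrary analytic disc. For a complex norm $N$ on $\C^n$, write $B_N(q,r)=\{z:N(z-q)<r\}$. Let $\D$ be the unit disc.

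\begin{theorem}\label{thm:estimate}
Let $\Omega\subset\C^n$ be a domain, $f\in\Hol(\Omega,\Omega)$ and $\varepsilon>0$. Suppose that
\begin{equation}\label{eq:small}
B_N(q,2)\subset\Omega\qquad\text{and}\qquad N(f(z)-z)\leq\varepsilon\quad(z\in B_N(q,2)).
\end{equation}
Let $0<c<1$, and let $\phi\in\Hol(\D,\Omega)$ map $\{|\zeta|\leq c\}$ into $B_N(q,1)$. Then, for every $u\in\Hol(\Omega,\D)$,
\[
|u(f(\phi(\zeta)))-u(\phi(\zeta))|\leq\frac{96\,\varepsilon}{c\,(1-|\zeta|)^2}\qquad(\zeta\in\D).
\]
\end{theorem}

The idea is to average $u$ over the iterates $f^k$ with the Poisson weights $e^{-t}t^k/k!$. The average is an entire function of $t$. It is bounded on all of $\Omega$ for $t\geq0$, and near $q$ for complex $t$ of size up to about $1/\varepsilon$. The maximum principle on an annulus combines these two bounds.

The closest earlier estimates are those of Christodoulou and Short~\cite{CS} for the disc and of Lou, Qiao, Wang and Zhong~\cite[Theorem~1.5]{LQWZ} for convex domains. The plan of deducing boundary rigidity from an interior estimate is Zimmer's~\cite{Zimmer}, and the balls and sectors to which we apply ours are taken from~\cite[Section~4]{LQWZ}. The proof in~\cite{LQWZ} uses Lempert's geodesics and their left inverses, nonlinear resolvents, a reduction to maps with a fixed point, a bound for an operator norm by a spectral radius, and boundary estimates for the Kobayashi distance. None of these enters our proofs of Theorems~\ref{thm:smooth}, \ref{thm:cone} and~\ref{thm:estimate}.

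Our tools have precedents in other subjects, although we quote no result from them. Growth estimates for entire functions are a classical way to show that a dissipative operator vanishes~\cite{BoKa,LP}. Bounds like Lemma~\ref{lem:differences} for finite differences of iterates are familiar in the averaging theory of near-identity maps; see Gelfreich and Vieiro~\cite{GV}. The annulus argument is an elementary instance of the estimate behind Bernstein's theorem on separately analytic functions; see~\cite{JP}.

Although the boundary theorems no longer depend on it, the quantitative Cartan theorem \cite[Theorem~1.5]{LQWZ} also follows from Theorem~\ref{thm:estimate}. Here $K_\Omega$ is the Kobayashi distance, normalized by $\tanh K_\D(0,r)=r$, while $\kappa_\Omega$ is the Kobayashi metric and $\rho$ is the spectral radius.

\begin{corollary}[Lou, Qiao, Wang and Zhong]\label{cor:cartan}
If $\Omega\subset\C^n$ is a bounded convex domain, $f\in\Hol(\Omega,\Omega)$ and $q,z\in\Omega$, then
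\[
|f(z)-z|\leq C_n\diam(\Omega)\,e^{4K_\Omega(q,z)}\bigl(\kappa_\Omega(q;f(q)-q)+\rho(df_q-I)\bigr),
\]
with a constant $C_n$ that depends only on $n$.
\end{corollary}

\section{Preliminaries}

\noindent\textit{Notation.} In what follows, $f\in\Hol(\Omega,\Omega)$ and $G=f-\id_\Omega$.
\begin{enumerate}
\renewcommand{\labelenumi}{\arabic{enumi}.}
\item The Hermitian product, norm and open balls of Euclidean $\C^n$ are written $\langle\cdot,\cdot\rangle$, $|\cdot|$ and $B(q,r)$.
\item $\HH=\{w\in\C:\Rea w>0\}$. Powers on $\HH$ are principal values.
\item $\norm u_U=\sup_U|u|$, and $H^\infty(\Omega)$ is the Banach space of bounded holomorphic functions on $\Omega$ with the norm $\norm\cdot_\Omega$.
\end{enumerate}

\noindent\textit{The difference operator.} Define operators on $H^\infty(\Omega)$ by
\[
Tu=u\circ f,\qquad \Delta=T-I.
\]
Clearly $\norm T\leq1$ and $\norm\Delta\leq2$. Where $f$ is close to the identity, the powers of $\Delta$ satisfy a better bound.

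\begin{lemma}\label{lem:differences}
If \eqref{eq:small} holds, then
\[
\norm{\Delta^ju}_{B_N(q,1)}\leq(2j\varepsilon)^j\norm u_\Omega\qquad(u\in H^\infty(\Omega),\ j\geq1).
\]
\end{lemma}

\begin{proof}
If $j\varepsilon\geq1$, this follows from $\norm\Delta\leq2$. Assume that $j\varepsilon<1$. Let $g\in H^\infty(\Omega)$, $1\leq s\leq2-1/j$ and $z\in B_N(q,s)$. For $|\xi|<1/(j\varepsilon)$, the point $z+\xi G(z)$ lies in $B_N(q,s+1/j)$. Apply the Schwarz lemma to $\xi\mapsto g(z+\xi G(z))-g(z)$ on this disc and evaluate at $\xi=1$. This gives
\[
\norm{\Delta g}_{B_N(q,s)}\leq2j\varepsilon\,\norm g_{B_N(q,s+1/j)}.
\]
Using this inequality $j$ times, we pass from the radius $1$ to the radius $2$.
\end{proof}

\section{A quantitative uniqueness theorem along analytic discs}

This section contains the proof of the main estimate.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
For $|\zeta|\leq c$ the assertion follows from Lemma~\ref{lem:differences} with $j=1$. To treat $|\zeta|>c$, consider the holomorphic function
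\[
F(z,t)=(e^{t\Delta}u)(z)=\sum_{j=0}^\infty\frac{t^j}{j!}\,\Delta^ju(z)\qquad(z\in\Omega,\ t\in\C).
\]
Since $e^{t\Delta}=e^{-t}e^{tT}$ and $\norm T\leq1$, we have
\begin{equation}\label{eq:global}
|F(z,t)|\leq e^{|t|-\Rea t}\qquad(z\in\Omega,\ t\in\C).
\end{equation}
Since $j^j\leq3^jj!$, Lemma~\ref{lem:differences} gives
\begin{equation}\label{eq:local}
|F(z,t)|\leq\sum_{j=0}^\infty(6\varepsilon|t|)^j\leq2\qquad\Bigl(z\in B_N(q,1),\ |t|\leq\frac1{12\varepsilon}\Bigr).
\end{equation}

Put $\tau=c/(48\varepsilon)$ and
\[
J(\xi)=\tau\,(2-\xi-\xi^{-1})=-\tau\,\frac{(1-\xi)^2}{\xi}.
\]
On the unit circle $J$ is real and nonnegative, and on $|\xi|=c$ we have $|J|\leq4\tau/c=1/(12\varepsilon)$. For $|\sigma|=1$, the function
\[
\zeta\longmapsto F\bigl(\phi(\zeta),J(\sigma\zeta)\bigr)
\]
is holomorphic on $0<|\zeta|<1$. Its modulus is at most $2$ on $|\zeta|=c$ by \eqref{eq:local}, and has upper limit at most $1$ as $|\zeta|\to1$ by \eqref{eq:global}. By the maximum principle,
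\begin{equation}\label{eq:annulus}
\bigl|F\bigl(\phi(\zeta),J(\sigma\zeta)\bigr)\bigr|\leq2\qquad(c<|\zeta|<1,\ |\sigma|=1).
\end{equation}

Now fix $\zeta$ with $r=|\zeta|\in(c,1)$, and put $z=\phi(\zeta)$. As $\sigma$ varies, $J(\sigma\zeta)$ traces an ellipse with center $2\tau$ and horizontal semiaxis $\tau(r+r^{-1})>2\tau$. This ellipse surrounds $0$, and its distance from $0$ is at least $\tau(1-r)^2$ by the second formula for $J$. By \eqref{eq:annulus}, the entire function $F(z,\cdot)$ is bounded by $2$ on the ellipse, and hence on the disc $|t|\leq\tau(1-r)^2$. Cauchy's estimate yields
\[
|u(f(z))-u(z)|=\Bigl|\frac{\partial F}{\partial t}(z,0)\Bigr|\leq\frac{2}{\tau(1-r)^2}=\frac{96\,\varepsilon}{c\,(1-r)^2}.\qedhere
\]
\end{proof}

\section{The two boundary rigidity theorems}

We deduce Theorems~\ref{thm:smooth} and~\ref{thm:cone} from a common criterion. The parameter $y$ below serves only to make the discs fill an open set.

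\begin{proposition}\label{prop:criterion}
Let $\Omega$ be bounded, $p\in\partial\Omega$, $v\in\C^n$ and $\beta,\eta>0$. Suppose that the following conditions hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The ball $B(p+rv,2\eta r)$ lies in $\Omega$ for small $r>0$, and the supremum of $|G|$ over it is $o(r^{1+2/\beta})$ as $r\to0$.
\item There is a holomorphic function $\lambda:\HH\to\C\setminus\{0\}$ such that $\lambda(w)/w^\beta\to1$ as $w\to0$ and
\[
h_y(w):=p+\lambda(w)v+\lambda(w)^2y\in\Omega\qquad(w\in\HH,\ y\in B(0,1)).
\]
\end{enumerate}
Then $f=\id_\Omega$.
\end{proposition}

\begin{proof}
Let $\mu(\zeta)=(1+\zeta)/(1-\zeta)$, and choose $c\in(0,1)$ so that $|\mu(\zeta)^\beta v-v|\leq\eta/2$ for $|\zeta|\leq c$. Fix $y\in B(0,1)$. For small $s>0$, put
\[
r=s^\beta,\qquad q=p+rv,\qquad N=\frac{|\cdot|}{\eta r},\qquad\phi_s(\zeta)=h_y(s\mu(\zeta)).
\]
By (a), condition \eqref{eq:small} holds with $\varepsilon=o(r^{2/\beta})=o(s^2)$. By (b), $(\phi_s-p)/r\to\mu^\beta v$ uniformly on $\{|\zeta|\leq c\}$ as $s\to0$. Hence $\phi_s$ maps this disc into $B_N(q,1)$ when $s$ is small.

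The point $\zeta_s=(1-s)/(1+s)$ satisfies $\phi_s(\zeta_s)=h_y(1)$ and $1-\zeta_s\geq s$. For every $u\in\Hol(\Omega,\D)$, Theorem~\ref{thm:estimate} therefore gives
\[
|\Delta u(h_y(1))|\leq\frac{96\,\varepsilon}{cs^2}\longrightarrow0\qquad(s\to0).
\]
As $\Omega$ is bounded, we may take for $u$ a small multiple of any coordinate function. Thus $f$ fixes $h_y(1)$. These points fill a ball of radius $|\lambda(1)|^2$ as $y$ varies, so $f=\id_\Omega$ by the identity theorem.
\end{proof}

It remains to write down a function $\lambda$ in each case.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
We apply Proposition~\ref{prop:criterion} with $\beta=1$ and with $v$ the inner unit normal at $p$. The first order expansion of a $C^{1,\alpha}$ defining function provides $L,r_0>0$ such that
\begin{equation}\label{eq:inner}
p+x\in\Omega\qquad\text{whenever }|x|<r_0\text{ and }\Rea\langle x,v\rangle>L|x|^{1+\alpha}.
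\end{equation}

Choose $\eta>0$ with $1+2\eta<a(1-3\eta)$. By \eqref{eq:inner}, $B(p+rv,(1-\eta)r)\subset\Omega$ for small $r$. Every $z\in B(p+rv,2\eta r)$ then satisfies
\[
|z-p|<(1+2\eta)r<a(1-3\eta)r\leq a\dist(z,\partial\Omega).
\]
So this ball lies in $\Gamma_a(p)$, and (a) follows from the hypothesis on $f$.

For (b), put $\gamma=1-\alpha/2$ and $b=\frac12\cos(\gamma\pi/2)>0$. Given $A\geq1$, define
\[
\lambda(w)=\frac1{A+w^{-1}+w^{-\gamma}}\qquad(w\in\HH).
\]
Then $0<|\lambda|\leq1/A$, and $\lambda(w)/w\to1$ as $w\to0$. From $|\lambda|^{-1}\leq2(A+|w|^{-1})$ we get $|\lambda|^{-\gamma}\leq2(A+|w|^{-\gamma})$. Consequently,
\[
\Rea\lambda=|\lambda|^2\Rea\frac1\lambda\geq2b\,|\lambda|^2(A+|w|^{-\gamma})\geq b\,|\lambda|^{1+\alpha/2}.
\]
For $|y|<1$, the vector $x=\lambda v+\lambda^2y$ thus satisfies
\[
|x|\leq2|\lambda|\leq2/A,\qquad\Rea\langle x,v\rangle\geq b\,|\lambda|^{1+\alpha/2}-|\lambda|^2.
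\]
Since $1+\alpha/2<1+\alpha\leq2$, both inequalities in \eqref{eq:inner} hold for all $w$ and $y$ once $A$ is large. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Pick $\beta$ with $2/(m-1)<\beta<\theta_p/\pi$, and a unit vector $v$ such that $C_p$ contains the arc $\{e^{it}v:|t|\leq\beta\pi/2\}$. By compactness of the arc, there is an $\eta>0$ such that
\[
p+\xi v'\in\Omega\qquad(0<|\xi|<\eta,\ |\Arg\xi|\leq\beta\pi/2,\ |v'-v|<2\eta).
\]
Taking $\xi=r>0$ and using $m>1+2/\beta$, we obtain (a). For (b), let
\[
\lambda(w)=(A+w^{-1})^{-\beta},\qquad A=\eta^{-1/\beta},
\]
and take $\xi=\lambda(w)$ and $v'=v+\lambda(w)y$. Proposition~\ref{prop:criterion} gives $f=\id_\Omega$.
\end{proof}

\begin{remark}\label{rem:dini}
Theorem~\ref{thm:smooth} remains true if $\partial\Omega$ is $C^1$ near $p$ with a Dini continuous normal. In this case \eqref{eq:inner} holds with $|x|\omega(|x|)$ in place of $L|x|^{1+\alpha}$, where $\omega$ is nondecreasing, $\omega(s)\geq s$ and $\int_0^1\omega(s)\,ds/s<\infty$. The proof of (a) is unchanged. For (b), define $\lambda_0$ on $\HH$ by
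\[
\frac1{\lambda_0(w)}=\frac1w+200\int_0^1\frac{\omega(s)}{s(s+w)}\,ds.
\]
Since $|w|\leq|s+w|$, dominated convergence gives $w/\lambda_0(w)\to1$ as $w\to0$. In particular, $|w|/2\leq|\lambda_0|\leq2|w|$ for small $w$. The integrand has real part at least $\omega(s)/(s+|w|)^2$. Keeping only the interval $4|w|\leq s\leq5|w|$, we find for small $w$ that
\[
\Rea\lambda_0\geq200\,|\lambda_0|^2\,\frac{\omega(4|w|)}{30|w|}>3|\lambda_0|\,\omega(2|\lambda_0|).
\]
For such $w$ and $|y|<1$, the vector $x=\lambda_0v+\lambda_0^2y$ satisfies $\Rea\langle x,v\rangle>2|\lambda_0|\omega(2|\lambda_0|)\geq|x|\omega(|x|)$. Hence (b) holds with $\lambda(w)=\lambda_0(w/(1+Aw))$ for large $A$.
\end{remark}

\section{The estimate in terms of the Kobayashi distance}

Here we derive Corollary~\ref{cor:cartan}; the preceding proofs are independent of this section. We need one consequence of Lempert's work~\cite{Lempert} (see~\cite[Corollary~2.8]{Zimmer}): for points $q,z$ of a bounded convex domain $\Omega$, there is a disc $\psi\in\Hol(\D,\Omega)$ with $\psi(0)=q$ and $\psi(\tanh K_\Omega(q,z))=z$. The spectral radius will come from the freedom to choose the norm $N$ in Theorem~\ref{thm:estimate}.

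\begin{proof}[Proof of Corollary~\ref{cor:cartan}]
Assume that $q=0$, and put
\[
E=\kappa_\Omega(0;G(0))+\rho(dG_0),\qquad
M=\sup\bigl\{e^{-4K_\Omega(0,z)}|\Delta u(z)|:z\in\Omega,\ u\in\Hol(\Omega,\D)\bigr\}.
\]
It suffices to prove $M\leq C_nE$, because we can then take $u=\langle\cdot,v\rangle/\diam(\Omega)$ with $|v|=1$. Since $M\leq2$, we may assume that $E\leq1/2$. Below, $C$ denotes constants that depend only on $n$.

We first bound $G$ near $0$ in terms of $M$. Let $\Lambda$ be the set of complex linear functionals $\ell$ with $\Rea\ell<1$ on $\Omega$, and let $P(v)=\sup_{\ell\in\Lambda}|\ell(v)|$. This is a complex norm, and $B_P(0,1)\subset\Omega$ by the separation theorem for convex sets. For any $\psi\in\Hol(\D,\Omega)$, the Borel--Carath\'eodory inequality for the functions $\ell\circ\psi$ gives
\begin{equation}\label{eq:BC}
P(\psi(\zeta)-\psi(0))\leq\frac{2|\zeta|}{1-|\zeta|}\bigl(1+P(\psi(0))\bigr).
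\end{equation}
In particular $P\leq2\kappa_\Omega(0;\cdot)$, so $P(f(0))\leq2E\leq1$. Let $P(z)<1/2$. The disc $\zeta\mapsto2\zeta z$ shows that $e^{4K_\Omega(0,z)}\leq9$, and \eqref{eq:BC} for $\psi(\zeta)=f(2\zeta z)$ shows that $P(f(z))\leq5$. For $\ell\in\Lambda$, the function $u=\ell/(2-\ell)$ maps $\Omega$ into $\D$, and
\[
\ell(G(z))=\tfrac12\bigl(2-\ell(z)\bigr)\bigl(2-\ell(f(z))\bigr)\Delta u(z).
\]
Therefore
\begin{equation}\label{eq:near}
P(G(z))\leq80M\qquad(P(z)<1/2).
\end{equation}

Next we choose $N$. Linear changes of coordinates do not affect $E$ or $M$. In an Auerbach basis for $P$ we have $\max|v_i|\leq P(v)\leq\sum|v_i|$, and so $n^{-1/2}|v|\leq P(v)\leq n^{1/2}|v|$. A further unitary change preserves the last two inequalities and makes $dG_0=(a_{ij})$ upper triangular. We have $|G(0)|\leq CE$ and $|a_{ii}|\leq E$. By \eqref{eq:near} and Cauchy's estimates,
\[
|a_{ij}|\leq CM,\qquad|G(z)-G(0)-dG_0z|\leq CM|z|^2\quad(P(z)\leq1/4).
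\]
For a positive integer $k$, put
\[
\eta=2^{-k/(3n)},\qquad N(v)=\max_{1\leq i\leq n}\eta^{-n-i}|v_i|.
\]
If $k$ is large in terms of $n$, then $N(z)<2$ implies $P(z)\leq1/4$ and
\[
|G_i(z)|\leq CE+CM\eta^{n+i+1}+CM\eta^{2n+2}\qquad(1\leq i\leq n).
\]
Unless $M=0$, when there is nothing to prove, \eqref{eq:small} thus holds with $\varepsilon=C(\eta^{-2n}E+\eta M)>0$.

Finally, let $z\in\Omega$ and $r=\tanh K_\Omega(0,z)$. Take $\psi\in\Hol(\D,\Omega)$ with $\psi(0)=0$ and $\psi(r)=z$, and set $\phi(\zeta)=\psi(\zeta^k)$. For $|\zeta|\leq1/2$, inequality \eqref{eq:BC} gives
\[
N(\phi(\zeta))\leq C\eta^{-2n}2^{-k}=C\eta^n,
\]
which is less than $1$ for large $k$. Apply Theorem~\ref{thm:estimate} with $c=1/2$ and $\zeta=r^{1/k}$. Since
\[
(1-r^{1/k})^{-2}\leq k^2(1-r)^{-2}\leq k^2e^{4K_\Omega(0,z)},
\]
taking the supremum over $z$ and $u$ yields
\[
M\leq Ck^2(\eta^{-2n}E+\eta M).
\]
As $k^2\eta\to0$ when $k\to\infty$, we can fix $k=k(n)$ so that also $Ck^2\eta\leq1/2$. Then $M\leq C_nE$.
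\end{proof}

\section{Examples}

We close by showing that the exponent in Theorem~\ref{thm:estimate} is optimal and that boundedness, unlike convexity, cannot be dropped from the boundary theorems.

\begin{example}
Consider the map $f(z)=z-(z-1)^3/10$ of Burns and Krantz~\cite{BK}. On the unit circle, $f(z)=z(1-t+tz)$ with $t=|z-1|^2/10\in[0,1]$, so $f\in\Hol(\D,\D)$. Run the proof of Proposition~\ref{prop:criterion} with $p=1$, $v=-1$ and $\beta=1$. Now $\varepsilon=O(s^2)$. If Theorem~\ref{thm:estimate} held with a power of $1-|\zeta|$ smaller than $2$, that proof would give the false conclusion $f=\id_\D$.
\end{example}

\begin{example}
Let $\Omega=\D\times\C$ and $p=(1,0)$. For each integer $m\geq1$, the map $f(z_1,z_2)=(z_1,z_2+(1-z_1)^m)$ is an automorphism of $\Omega$ other than the identity, and $f(z)=z+O(|z-p|^m)$.
\end{example}

\end{document}
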